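\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.6in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Norm}[1]{\left\|#1\right\|}
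\newcommand{\InPrd}[1]{\left\langle #1\right\rangle}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\re}{Re}

\title{Tychonoff's counterexample and the critical noise exponent
for the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\begin{minipage}{5in}
\footnotesize\textbf{Abstract:}
We determine how strong a multiplicative space-time white noise must be in order to
remove Tychonoff's non-uniqueness for the heat equation on $\R$. Let the noise coefficient
be Lipschitz and grow like $|u|^\gamma$, and let the initial data be a measure.
We prove that solutions subject to no growth, sign or moment condition are unique
if and only if $\gamma>\sqrt2\,e^{-\pi/4}=0.6447\ldots$.
At and below this exponent we construct a continuum of solutions with different laws.
\end{minipage}
\end{center}

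\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{E:SHE}
\begin{cases}
\displaystyle\Big(\frac{\partial}{\partial t}-\frac{\nu}{2}\frac{\partial^2}{\partial x^2}\Big)u(t,x)
=\rho(u(t,x))\,\dot W(t,x), & t>0,\ x\in\R,\\
u(0,\cdot)=\mu.
\end{cases}
\end{equation}
Here $\nu>0$, the noise $\dot W$ is white in space and time, and $\rho$ is globally Lipschitz.
As in \cite{CD15,CHN}, we take $\mu$ from the class $\calM_H(\R)$ of signed measures with
$\int e^{-ax^2}|\mu|(\ud x)<\infty$ for every $a>0$. Put
\[
G_\nu(t,x)=(2\pi\nu t)^{-1/2}e^{-x^2/(2\nu t)},\qquad J_0(t,x)=(\mu*G_\nu(t,\cdot))(x).
\]
Chen and Dalang \cite{CD15} proved that the integral equation
\begin{equation}\label{E:Mild}
U(t,x)=J_0(t,x)+\int_0^t\int_\R G_\nu(t-s,x-y)\rho(U(s,y))\,W(\ud s,\ud y)
\end{equation}
has a unique random field solution, called the \emph{mild solution}. For $\rho(z)=\lambda z$,
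Chen, Hu and Nualart \cite{CHN} computed its two-point correlation function and gave a meaning
to the Feynman-Kac formula for its higher correlations, for every $\mu\in\calM_H(\R)$.

These are results about \eqref{E:Mild}, which contains a hidden condition at spatial infinity.
Equation \eqref{E:SHE} is local and contains none. For $\rho\equiv0$ the two are not equivalent:
Tychonoff \cite{Tychonoff} found a smooth nonzero solution of the heat equation with zero initial
data. One recovers uniqueness by restricting the growth \cite{Tychonoff,Tacklind} or the sign
\cite{Widder} of the solution. Adding Tychonoff's function to $U$ shows that additive noise does not
help. For multiplicative noise, the uniqueness theorems that we know either restrict the growth,
as do Shiga \cite{Shiga} and Salins \cite{Salins}, or start from the integral equation, as does the
recent theorem of Jim\'enez \cite{Jimenez} for L\'evy noise.

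\bigskip
Our goal is to decide when \eqref{E:SHE} by itself determines the solution.
The answer depends on the growth of $\rho$ at infinity, through the number
\begin{equation}\label{E:gc}
\gamma_c:=\sqrt2\,e^{-\pi/4}=0.6447\ldots.
\end{equation}
If $|\rho(z)|$ grows like $|z|^\gamma$ with $\gamma>\gamma_c$, then every solution is the mild one.
If $\gamma\le\gamma_c$, then uniqueness fails, both pathwise and in law.

The mechanism is as follows. Tychonoff's solution is fed from infinity by a huge signal, which
oscillates so fast that little of it reaches the origin. A multiplicative noise converts part of
this signal into low frequencies, which are hardly damped. They must be cancelled by a further
signal from infinity. This signal cannot anticipate the noise, and it produces more noise of its
own. The loop can be closed exactly when $\gamma\le\gamma_c$. The value \eqref{E:gc} comes from the
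identity
\begin{equation}\label{E:Ray}
\re(\kappa\log\kappa)=r\log(\gamma_c r)\qquad\text{for }\kappa=r(1\pm i),\ r>0.
\end{equation}
On these two rays the caloric function $e^{\kappa^2t+\kappa x}$ oscillates in time without growing.

This effect differs from the regularization of irregular drifts by noise \cite{BM}.
It also differs from the threshold $3/4$ of \cite{MP,MMP}, which concerns the H\"older continuity of
$\rho$. Our coefficients may be smooth.

\bigskip
The results are stated in Section \ref{S:Main}, and Section \ref{S:Lem} collects some local
estimates. Uniqueness, Theorem \ref{T:Uni}, is proved in Section \ref{S:Uni}.
Non-uniqueness, Theorem \ref{T:Non}, is proved in Section \ref{S:Non}.

We write $\Norm{\cdot}_p$ for the norm of $L^p(\Omega)$, $\InPrd{\cdot,\cdot}$ for the pairing in
the space variable, and $\star$ for convolution in space and time.

\section{Main Results}\label{S:Main}
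\subsection{Uniqueness without conditions at infinity}
Filtrations satisfy the usual conditions. The noise is an $(\calF_t)$-white noise, and the
filtration may be larger than the one it generates.

\begin{definition}\label{D:Sol}
A \emph{solution} to \eqref{E:SHE} is an adapted random field $u$ which is a.s.\ continuous on
$(0,\infty)\times\R$ and square integrable on its bounded subsets, and which satisfies
\[
\InPrd{u(t),\phi}=\InPrd{\mu,\phi}+\frac\nu2\int_0^t\InPrd{u(s),\phi''}\ud s
+\int_0^t\int_\R\phi(y)\rho(u(s,y))\,W(\ud s,\ud y)\quad\text{a.s.}
\]
for all $t>0$ and $\phi\in C_c^\infty(\R)$.
\end{definition}

The mild solution has a continuous version \cite{CD14}. By the stochastic Fubini theorem it is a
solution in this sense. We say that $\rho$ has \emph{growth exponent} $\gamma\in[0,1]$ if
\begin{equation}\label{E:Growth}
0<\liminf_{|z|\to\infty}\frac{|\rho(z)|}{|z|^\gamma}\le
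\limsup_{|z|\to\infty}\frac{|\rho(z)|}{|z|^\gamma}<\infty .
\end{equation}

\begin{theorem}\label{T:Uni}
Suppose that $\mu\in\calM_H(\R)$ and that $\rho$ has growth exponent $\gamma>\gamma_c$.
Then every solution to \eqref{E:SHE} is indistinguishable from the mild solution driven by the
same noise.
\end{theorem}

In particular, the moment bounds of \cite{CD15,CHN} then apply to every solution, although no moment
is assumed to be finite.

\subsection{Stochastic Tychonoff solutions}
\begin{theorem}\label{T:Non}
Suppose that $\mu\in\calM_H(\R)$ and that $\rho(z)=O(|z|^{\gamma_c})$ as $|z|\to\infty$.
There is a smooth solution $V$ of the deterministic heat equation, which vanishes for $t\le0$ but on
no strip $(0,t_0)\times\R$, with the following property. For each $a\in\R$, some filtered probability
space carries a solution $u$ to \eqref{E:SHE} such that
\[
\E[u(t,x)]=J_0(t,x)+aV(t,x).
\]
Moreover, for all $p\ge2$ and $T>0$ there is $C$ such that
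$\Norm{u(t,x)}_p\le t^{-1/2}\exp(Ce^{|x|})$ on $(0,T]\times\R$.
\end{theorem}

\begin{corollary}
Let $\mu\in\calM_H(\R)$, and let $\rho$ have growth exponent $\gamma\in[0,1]$.
Pathwise uniqueness and uniqueness in law for \eqref{E:SHE} both hold if $\gamma>\gamma_c$,
and both fail if $\gamma\le\gamma_c$.
\end{corollary}
\begin{proof}
The mild solution is a measurable function of the noise, so Theorem \ref{T:Uni} gives the first claim.
The space in Theorem \ref{T:Non} with $a=1$ also carries the mild solution, whose mean is $J_0$.
\end{proof}

\begin{example}[Zero initial data]
Let $\rho(z)=z(1+z^2)^{(\gamma-1)/2}$ and $\mu=0$. For $\gamma=2/3$ the only solution is $u\equiv0$.
For $\gamma=3/5$ there are nonzero solutions with finite moments of all orders.
\end{example}

\begin{remark}
The solutions in Theorem \ref{T:Non} are obtained by compactness. We do not claim that they are
functions of the noise alone, nor that their growth is the smallest possible when $\gamma<\gamma_c$.
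\end{remark}

\section{Some lemmas}\label{S:Lem}
A linear change of time only multiplies $\rho$ by a constant, so from now on $\nu=2$.
We write $G=G_2$, extended by zero to $t\le0$. Let $L$ be the Lipschitz constant of $\rho$, and fix
$\delta_*\in(0,1]$ with $L\delta_*^{1/4}\le1/2$. Since $G^2(t,x)=(8\pi t)^{-1/2}G(t/2,x)$, the
semigroup property gives
\begin{equation}\label{E:GG}
G^2\star G^2=\sqrt{\pi t/8}\;G^2,\qquad G^2\star G^2\star G^2\le C.
\end{equation}
These are terms of the series for the second moment in \cite{CD15}.

\begin{lemma}\label{L:Weak}
Let $H=G\star\fm$, where $\fm$ is a nonnegative measure on $[0,\infty)\times\R$.
Then $G^2\star H^2\le\sqrt t\,H^2$. If $\delta\le\delta_*$ and a bounded function $\Xi\ge0$ on
$(0,\delta]\times\R$ satisfies $\Xi\le H+L(G^2\star\Xi^2)^{1/2}$, then
\[
\Xi\le2H\quad\text{and}\quad L(G^2\star\Xi^2)^{1/2}\le2L\delta^{1/4}H.
\]
\end{lemma}
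\begin{proof}
The first claim follows from \eqref{E:GG} and Minkowski's inequality. The map
$\mathcal T\Xi=L(G^2\star\Xi^2)^{1/2}$ is monotone and sublinear. It satisfies
$\mathcal TH\le L\delta^{1/4}H\le H/2$ and $\mathcal T1\le1/2$. Iterate $\Xi\le H+\mathcal T\Xi$.
\end{proof}

For even $p$ and $t\le T$, \cite[Theorem 2.4]{CD15} gives
$\Norm{U}_p^2\le C(1+J_0^2+G^2\star J_0^2)$. By Lemma \ref{L:Weak}, for every $a>0$,
\begin{equation}\label{E:UMom}
\Norm{U(t,x)}_p\le C\big(1+(|\mu|*G(t,\cdot))(x)\big)\le C_{a,p,T}\,t^{-1/2}e^{ax^2}.
\end{equation}

Next, let $I$ be a bounded open interval and $\sigma$ a stopping time. Let $w$ be adapted,
continuous for $t>0$ and square integrable on bounded sets. Suppose that $w$ solves
$\partial_tw=\partial_x^2w+g\dot W$ weakly on $(0,\sigma)\times I$, with zero initial data in $I$.
Write $\bar w=w1_{\{t\le\sigma\}}$ and $\bar g=g1_{\{t\le\sigma\}}$. For $\chi\in C_c^\infty(I)$, testing
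against $\chi(z)G(t-s,x-z)$ shows that, a.s.\ on $\{t\le\sigma\}$,
\begin{equation}\label{E:Duh}
\chi(x)w(t,x)=\calD(t,x)+\int_0^t\int_\R G(t-s,x-z)\chi(z)\bar g(s,z)\,W(\ud s,\ud z),
\end{equation}
where
\[
\calD(t,x)=\int_0^t\int_\R\big[\chi''(z)G(t-s,x-z)+2\chi'(z)\partial_zG(t-s,x-z)\big]\bar w(s,z)\,\ud z\,\ud s .
\]

\begin{lemma}\label{L:Loc}
In this setting, assume that $|g|\le L|w|$.
\begin{enumerate}
\item[(1)] Suppose that $\Norm{\bar w}_2\le M$ on $(0,\delta]\times I$, where $\delta\le\min(\delta_*,r^2)$.
If $t\le\delta$ and $\mathrm{dist}(x,I^c)\ge r$, then $\Norm{\bar w(t,x)}_2\le CMe^{-r^2/(48\delta)}$.
\item[(2)] Suppose that $\Norm{\bar w}_{50}\le M$ on $(0,T]\times I$. Let $J$ be an interval with $|J|\le1$ and
$\mathrm{dist}(J,I^c)\ge r$, where $r\le1$. Then $w$, extended by zero at $t=0$, is H\"older continuous of
order $1/5$ on $[0,\sigma\wedge T]\times J$. Its seminorm has mean at most $C_TMr^{-C}$.
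\end{enumerate}
\end{lemma}
\begin{proof}
Take $0\le\chi\le1$, equal to $1$ at distance at least $r/2$ from $I^c$, with $|\chi^{(j)}|\le Cr^{-j}$.

(1) We may assume that $I=(-a-r/2,a+r/2)$. For every $k>0$,
\[
\Norm{\calD(t,x)}_2\le CMe^{-(a-|x|)_+^2/(8\delta)}\le C'Me^{2k^2\delta-ka}\,e^{k^2t}\cosh(kx)=:H(t,x).
\]
Lemma \ref{L:Weak} and \eqref{E:Duh} give $\Norm{\chi\bar w}_2\le2H$. Choose $k=r/(12\delta)$.

(2) For $x\in J$ the kernel in $\calD$ is smooth, with first derivatives bounded by $Cr^{-C}$.
By Burkholder's inequality, the increments of the stochastic integral in \eqref{E:Duh} have
$L^{50}$ norm at most $C_TM(|t-t'|^{1/4}+|x-x'|^{1/2})$. Both terms vanish at $t=0$.
Kolmogorov's criterion applies because $1/4-2/50>1/5$.
\end{proof}

\begin{lemma}\label{L:Zero}
Let $u$ be any solution. Then $v=u-U$ extends continuously to $[0,\infty)\times\R$ with $v(0,\cdot)=0$.
Moreover, $t^2e^{-x^2}|U(t,x)|$ is a.s.\ bounded on $(0,T]\times\R$ for each $T$.
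\end{lemma}
\begin{proof}
Formula \eqref{E:Duh} applies to $v$, with $|g|=|\rho(u)-\rho(U)|\le L|v|$. Fix intervals
$I_3\Subset I_2\Subset I_1\Subset I_0$, and stop when $\int_0^t\int_{I_0}v^2$ reaches $n$.
If $\chi\in C_c^\infty(I_k)$ equals $1$ near the closure of $I_{k+1}$, then $|\calD|\le C\sqrt n$ on
$(0,T]\times I_{k+1}$. Let $\fm$ be a finite measure on this set. Burkholder's inequality in the
Hilbert space $L^2(\fm)$ gives
\[
\Big\|\int\bar v^2\,\ud\fm\Big\|_{25}\le Cn|\fm|+C\Big\|\int\bar v^2\,\ud\fm'\Big\|_{25},
\]
where $\fm'$ is the measure on $(0,T]\times I_k$ with density
$(s,z)\mapsto\int G^2(t-s,x-z)\,\fm(\ud t,\ud x)$. Start from a point mass in $(0,T]\times I_3$ and apply
this three times. By \eqref{E:GG} the last measure has a bounded density. Hence
$\Norm{\bar v}_{50}^2\le Cn$ on $(0,T]\times I_3$. Apply Lemma \ref{L:Loc}(2) and let $n\to\infty$.

For the second claim, restart \eqref{E:Mild} at time $t_0/2$. By \eqref{E:UMom} and Burkholder's
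inequality, the increments of $U$ on $[t_0,2t_0]\times[j,j+1]$ have $L^{50}$ norm at most
$Ct_0^{-3/2}e^{j^2/2}(|t-t'|^{1/4}+|x-x'|^{1/2})$. So the supremum of $|U|$ on this rectangle has mean at
most $Ct_0^{-3/2}e^{j^2/2}$. Multiply by $t_0^2e^{-j^2+2|j|}$ and sum over $j\in\mathbb Z$ and dyadic $t_0\le T$.
\end{proof}

\section{Proof of Theorem \ref{T:Uni}}\label{S:Uni}
We bound the solution on $(-R,R)$ by an envelope that blows up at $\pm R$, and then lower the envelope
step by step. The obstruction to touching the envelope is a certain average of $u$.
The future of the solution forces this average to be small, while the noise forces it to be large.

For $m\ge1$, $b=m/(m+1)$ and $|\theta|\le\pi/4$, put
\[
k(\theta)=\Big(\frac{\cos b\theta}{\cos\theta}\Big)^{m+1}e^{i\theta},\qquad
q(\theta)=\re k(\theta),\qquad q_*=q(\pi/4).
\]
Then $|k|\ge1$, $q(0)=1$ and $q'/q=m(\tan\theta-\tan b\theta)$, so $1\le q\le q_*$. As $m\to\infty$,
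\[
q_*=\frac1{\sqrt2}\Big(\cos\frac{\pi}{4(m+1)}+\sin\frac{\pi}{4(m+1)}\Big)^{m+1}
\longrightarrow\frac{e^{\pi/4}}{\sqrt2}=\frac1{\gamma_c}.
\]
Since $\gamma>\gamma_c$, we can fix $m\ge24$ and $\eta\in(0,1/2)$ such that
\begin{equation}\label{E:Key}
\gamma(1-\eta)^{m+1}q_*\ge1 .
\end{equation}
For $R\ge4$ and $A\ge KR^2$, where $K\ge4$ will be large, define
\[
\Psi(x)=\Psi_A(x)=A\big[(1-|x|/R)^{-m}-1\big],\qquad|x|<R.
\]
Note that $\Psi(x)\ge mA|x|/R\ge Kx^2$. Given $y\in[1,R)$ and a small $\tau>0$, set
\[
N=\Psi(y),\quad B=A+N,\quad\ell=R-y,\quad\delta=\frac{\tau N\ell^2}{B^2},\quad T_1=\frac{C_1R^2}{A}.
\]
The constant $C_1\ge1$ depends only on $m$ and is fixed in Lemma \ref{L:Test}. We choose $\tau$ next,
and $K$ last. Since $N\ge A/R\ge\sqrt{KA}$, the number $N$ is as large as we wish, and
\begin{equation}\label{E:Poly}
R,\ B,\ 1/\ell,\ 1/\delta\le N^C,\qquad\delta\le R^2/A,\qquad\delta\le\delta_*,\qquad T_1\le1.
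\end{equation}
Constants do not depend on $R$, $A$, $y$ or the solution.

\subsection{A test function}
\begin{lemma}\label{L:Test}
There are a function $f\ge0$ on $\R$ and a smooth function $\varphi$ on $[0,T_1]\times\R$, both vanishing
for $x\notin[0,R-\eta\ell]$, such that
\begin{gather}
f+|\varphi|\le N^Ce^{-\gamma\Psi},\label{E:T1}\\
|\partial_t\varphi+\partial_x^2\varphi|+|\varphi(0,\cdot)-f|+|\varphi(T_1,\cdot)|\le N^Ce^{-\Psi},\label{E:T2}\\
(G(t,\cdot)*f)(z)\ge e^{-\gamma N+\tau N}\quad\text{if }\delta/2\le t\le\delta
\text{ and }|z-y|\le\tau N\ell/B.\label{E:T3}
\end{gather}
\end{lemma}
\begin{proof}
For $0\le x<R-\eta\ell$ write
\[
\xi=\frac{R-x}{\ell},\qquad d=\ell(\xi-\eta),\qquad F=\gamma(1-\eta)^{m+1}B(\xi-\eta)^{-m}.
\]
Then $\Psi=B\xi^{-m}-A$, and \eqref{E:Key} gives
\begin{equation}\label{E:qF}
q_*F\ge B\xi^{-m}\ge A.
\end{equation}
In particular $F\ge1$. As $F$ is a multiple of $d^{-m}$, there is $\beta>0$, independent of $x$, such that
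$F=\max_{r>0}(\beta r^b-rd)$. The maximum is attained at $r_0=mF/d$, and $\beta r_0^b=(m+1)F$.
Since $(m+1)b=m$, it follows that
\begin{equation}\label{E:Phase}
\re(\kappa d-\beta\kappa^b)=-q(\theta)F\qquad\text{for }\kappa=r_0k(\theta).
\end{equation}

\Step{1} Let $f_0(x)$ be the value at $d$ of the density of the positive stable law with Laplace
transform $e^{-\beta\kappa^b}$. By scaling, $d\,f_0$ is a function of $F$ alone. This function is positive and
continuous, and it is asymptotic to a multiple of $F^{1/2}e^{-F}$ as $F\to\infty$; see
\cite[Section 2.5]{Zolotarev}. Hence
\begin{equation}\label{E:Stable}
cF^{1/2}e^{-F}\le d\,f_0\le CF^{1/2}e^{-F}.
\end{equation}
Integrating along the arc $\kappa=r_0k(\theta)$, $|\theta|\le\pi/4$, define the real function
\[
\varphi_0(t,x)=\frac1{2\pi i}\int\exp\big(-\kappa^2t+\kappa d-\beta\kappa^b\big)\,\ud\kappa .
\]
Let $\Pi$ denote any quantity of the form $(NF)^C$. We claim that, for $0\le t\le T_1$,
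\begin{gather}
|\varphi_0|+|\partial_x\varphi_0|\le\Pi e^{-F},\label{E:P1}\\
|\partial_t\varphi_0+\partial_x^2\varphi_0|+|\varphi_0(0,\cdot)-f_0|+|\varphi_0(T_1,\cdot)|\le\Pi e^{-q_*F}.\label{E:P2}
\end{gather}
On the arc $\re\kappa^2\ge0$, so \eqref{E:Phase} gives \eqref{E:P1}. Bounds of this form hold for all
derivatives. Therefore $\varphi_0$ extends smoothly by zero to $d\le0$.

The integrand is analytic in $\kappa$ and is annihilated by $\partial_t+\partial_x^2$. So
$\partial_t\varphi_0+\partial_x^2\varphi_0$ consists only of terms from the moving endpoints
$r_0q_*(1\pm i)$. By \eqref{E:Phase} these are at most $\Pi e^{-q_*F}$.

Next, write $f_0$ as the inverse Laplace integral along the line $\kappa=r_0q_*(1+is)$, $s\in\R$.
The part $|s|\le1$ equals $\varphi_0(0,x)$ by Cauchy's theorem. The function $\re(1+is)^b$ increases
with $|s|$ and grows like $|s|^b$, and $\beta(r_0q_*)^b\ge1$. Hence the part $|s|\ge1$ is at most
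$Cr_0e^{-q_*F}$.

Finally, \eqref{E:qF} and $d\le R$ show that on the arc
\[
\re\kappa^2T_1\ge\frac{F^2}{d^2}\,T_1\cos2\theta\ge\frac{C_1}{q_*}F\cos2\theta\ge(q_*-q(\theta))F,
\]
if $C_1$ is large enough, because $q$ is even and Lipschitz. This completes the proof of \eqref{E:P2}.

\Step{2} Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ for $x\le0$ and to $1$ for
$x\ge1/A$, with $|\chi'|+|\chi''|\le CA^2$. Set
\[
f=e^{\gamma(A-\eta B)}\chi f_0,\qquad\varphi=e^{\gamma(A-\eta B)}\chi\varphi_0,\qquad
\Lambda=F-\gamma(A-\eta B).
\]
By convexity,
\[
\xi^{-m}\le(1-\eta)\Big(\frac{\xi-\eta}{1-\eta}\Big)^{-m}+\eta .
\]
Thus $\Lambda-\gamma\Psi\ge0$, with equality at $\xi=1$. By \eqref{E:qF} and $\gamma\le1$, we also have
$q_*F-\gamma(A-\eta B)-\Psi\ge0$. Both differences are at least $F-CB$, since $\Psi\le B\eta^{-m}$ on the
support. Therefore the factors $\Pi$ in \eqref{E:P1} and \eqref{E:P2} can be absorbed, leaving $N^C$.
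The terms with derivatives of $\chi$ live on $[0,1/A]$, where $\Psi\le C$.
This proves \eqref{E:T1} and \eqref{E:T2}.

\Step{3} Let $a=\tau N/B\le\tau$, and consider the points $x$ with $1+a\le\xi\le1+2a$.
Since $N/B\le my/R$, we have $a\ell\le\tau my$. For small $\tau$ these points therefore satisfy
$x\ge1/2$, and $\chi(x)=1$. As a function of $\xi$, $\Lambda$ is decreasing, with value $\gamma N$ and
derivative $-\gamma mB$ at $\xi=1$. So, for small $\tau$,
\[
\Lambda\le\gamma N-\tfrac12\gamma mBa\le\gamma N-6\tau N
\]
at these points. For $t$ and $z$ as in \eqref{E:T3},
\[
\frac{(z-x)^2}{4t}\le\frac{9a^2\ell^2}{2\delta}=\frac92\tau N .
\]
By \eqref{E:Stable} and \eqref{E:Poly}, these points contribute at least
$N^{-C}e^{-\gamma N+3\tau N/2}$ to the convolution. This proves \eqref{E:T3}.
\end{proof}

\subsection{A local estimate}
\begin{proposition}\label{P:Local}
There are $\epsilon\in(0,1/8)$, $K_0$ and $C$ with the following property. Let $R\ge4$,
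$A\ge K_0R^2$ and $1\le|y|<R$. Put $N=\Psi(y)$, $h=e^{-\epsilon N}$ and $Q=[0,h]\times[y-h,y+h]$.
Let $u$ be continuous on $[0,2T_1]\times\R$ and solve the equation there, with any $\calF_0$-measurable
initial value. Then the event
\[
\calE=\big\{|u|\le e^{\Psi+\epsilon N}\text{ on }[0,2T_1]\times(-R,R),\ \
|u|\ge e^{(1-\epsilon)N}\text{ on }Q\big\}
\]
has probability at most $C(R^2/A)^{1/4}$.
\end{proposition}
\begin{proof}
By symmetry we take $y\ge1$. Let $\epsilon=\tau/8$ and $R'=R-\eta\ell/2$. After conditioning on an event in
$\calF_0$, we may assume that $|u|\le e^{\Psi+\epsilon N}$ on $[-R',R']$ at time $0$. Let $\sigma$ be the first
time this bound fails, or $2T_1$ if it never does. Up to time $\sigma$, on $[-R',R']$,
\begin{equation}\label{E:Bds}
|\rho(u)|\le Ce^{\gamma\Psi+\epsilon N}\qquad\text{and}\qquad|u|\le e^{CB},
\end{equation}
where $C$ does not depend on $\tau$.

\Step{1} We first show that $\InPrd{u(\delta),f}$ is small on $\calE$. Test the equation against
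$\varphi(t-\delta,x)$ on $[\delta,\delta+T_1]$. By \eqref{E:T2}, on $\calE$,
\[
|\InPrd{u(\delta),f}|\le N^Ce^{\epsilon N}
+\Big|\int_\delta^{\delta+T_1}\!\!\int_\R1_{\{t\le\sigma\}}\varphi(t-\delta,x)\rho(u(t,x))\,W(\ud t,\ud x)\Big| .
\]
By \eqref{E:T1} and \eqref{E:Bds}, the stochastic integral has variance at most $N^Ce^{2\epsilon N}$. Hence
\begin{equation}\label{E:Small}
\PP\big(\calE,\ |\InPrd{u(\delta),f}|>e^{2\epsilon N}\big)\le e^{-\epsilon N}.
\end{equation}

\Step{2} We now compare solutions with different small sources. Bounding a concentration probability
through small changes of measure is a known device; see for instance \cite{Chatterjee}.
Let $n=\lceil\delta^{-1/4}\rceil$ and $g_0=e^{(\gamma-3\epsilon)N}1_Q$. For $1\le j\le n$, let $u_j$ be the
mild solution of
\[
\partial_tu_j=\partial_x^2u_j+jg_0+\rho(u_j)\dot W,\qquad u_j(0,\cdot)=u(0,\cdot)1_{[-R',R']} .
\]
Then $\Norm{u_j}_2\le e^{CB}$ on $[0,\delta]\times\R$. Put $X_j=\InPrd{u_j(\delta),f}$, $H=G\star g_0$ and
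$D=\InPrd{H(\delta),f}$. By \eqref{E:Poly}, $h\le\min(\delta/2,\tau N\ell/B)$. So \eqref{E:T3} gives
\[
D\ge2h^2e^{(\tau-3\epsilon)N}\ge e^{3\epsilon N}.
\]
For $i<j$, apply Lemma \ref{L:Weak} to $\Norm{u_j-u_i}_2$. It gives
\[
\Norm{u_j-u_i-(j-i)H}_2\le2L\delta^{1/4}(j-i)H .
\]
Because $f\ge0$, it follows that $\Norm{X_j-X_i-(j-i)D}_2\le2L\delta^{1/4}(j-i)D$.
By Chebyshev's inequality, any two of the events $\{|X_j|\le2e^{2\epsilon N}\}$ intersect with probability
at most $16L^2\delta^{1/2}$. Their probabilities therefore sum to at most $1+8L^2n^2\delta^{1/2}\le C$.
So we can fix an index $j$ with
\begin{equation}\label{E:Anti}
\PP\big(|X_j|\le2e^{2\epsilon N}\big)\le C\delta^{1/4}.
\end{equation}

\Step{3} Finally we transfer \eqref{E:Anti} to $u$. Define
\[
\vartheta=\frac{jg_0}{\rho(u)}\,1_{\{|u|\ge e^{(1-\epsilon)N}\}} .
\]
It is supported in $Q$, and the lower bound in \eqref{E:Growth} gives $|\vartheta|\le Cne^{-2\epsilon N}$.
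By Girsanov's theorem, $\dot W'=\dot W-\vartheta$ is a white noise under a probability $\PP'$ which agrees
with $\PP$ on $\calF_0$. The total variation distance between $\PP$ and $\PP'$ is at most
$Cne^{-2\epsilon N}\le e^{-\epsilon N}$. Define $u_j'$ and $X_j'$ as in Step 2, with $W'$ in place of $W$.
Then \eqref{E:Anti} holds for $X_j'$ under $\PP'$.

Let $\sigma'$ be the minimum of $\sigma$ and the first time at which the lower bound on $Q$ fails.
On $\calE$ we have $\sigma'=2T_1$. Before time $\sigma'$,
\[
\rho(u)\dot W=jg_0+\rho(u)\dot W' .
\]
Hence Lemma \ref{L:Loc}(1) applies under $\PP'$ to $w=u-u_j'$, with $I=(-R',R')$, $r=\eta\ell/2$ and
$M=e^{CB}$. Here $r^2/\delta\ge\eta^2B/(4\tau)$. If $\tau$ is small enough, then
$1_{\{\delta\le\sigma'\}}w(\delta,x)$ has $L^2(\PP')$ norm at most $e^{-B}$ on the support of $f$.
Together with \eqref{E:T1}, this gives
\[
\PP'\big(\calE,\ |\InPrd{u(\delta),f}-X_j'|>1\big)\le e^{-\epsilon N}.
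\]
Combining this with \eqref{E:Small}, \eqref{E:Anti} and the total variation bound, we obtain
$\PP(\calE)\le3e^{-\epsilon N}+C\delta^{1/4}$. The proposition follows from \eqref{E:Poly}.
\end{proof}

\subsection{From the local estimate to uniqueness}
Let $u$ be any solution and $v=u-U$. We show that $v$ falls into Tychonoff's growth class along a
sequence of intervals.

\begin{proposition}\label{P:Growth}
For $T>1$ and $\zeta>0$ there is $K'$ such that, for all large $R$,
\[
\PP\big(|v|\le e^{K'R^2}\text{ on }[0,T-1]\times[-R,R]\big)\ge1-\zeta .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{L:Zero}, there is $M\ge1$ such that the event
\[
\Omega_M=\big\{|v|\le M\text{ on }[0,T]\times[-1,1],\ \ |U|\le Mt^{-2}e^{x^2}\text{ on }(0,T]\times\R\big\}
\]
has probability at least $1-\zeta/2$. Put $\epsilon'=\epsilon/100$ and
\[
\calE(A,S)=\big\{|v|\le Me^{\Psi_A}\text{ on }[0,S]\times(-R,R)\big\}.
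\]
We claim that for $R\ge R_0(M,T)$, $A\ge K_0R^2$ and $2T_1<S\le T$,
\begin{equation}\label{E:Step}
\PP\Big(\big(\Omega_M\cap\calE(A,S)\big)\setminus\calE\big((1-\epsilon')A,\,S-2T_1\big)\Big)\le C(R^2/A)^{1/4},
\end{equation}
where $C$ does not depend on $M$ or $T$.

\Step{1} For each integer $k\ge A/R$, let
\[
J_k=\{x>0:\ k-1\le\Psi\le k+2\},\qquad I_k=\{x>0:\ k-2<\Psi<k+3\}.
\]
On $I_k$ we have $5\le\Psi'\le k^C$. So $|I_k|\le1$ and $\mathrm{dist}(J_k,I_k^c)\ge k^{-C}$.
Apply Lemma \ref{L:Loc}(2), stopping when $|v|$ first exceeds $Me^{k+3}$ on $I_k$, and do the same on $-I_k$.
By Markov's inequality, there is an event $\mathcal B$ with
\[
\PP(\mathcal B)\le C_TM\sum_{k\ge A/R}k^Ce^{-\epsilon'k}\le(R^2/A)^{1/4}
\]
such that on $\calE(A,S)\setminus\mathcal B$, for every $k$, the $1/5$-H\"older seminorm of $v$ on
$[0,S]\times(\pm J_k)$ is at most $e^{(1+\epsilon')k}$. Here we used $A/R\ge\sqrt A\ge R\ge R_0$.

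\Step{2} Call a point $(s,y)$ with $0<s\le S-2T_1$ and $1\le|y|<R$ \emph{bad} if
\[
|v(s,y)|>Me^{(1-\epsilon')N},\qquad N=\Psi(y).
\]
Suppose that $(s,y)$ is bad and that $\Omega'=(\Omega_M\cap\calE(A,S))\setminus\mathcal B$ occurs.
We check that $u(s+\cdot,\cdot)$ then satisfies both bounds in Proposition \ref{P:Local}.

Since $v(0,y)=0$, Step 1 with $k=\lfloor N\rfloor$ gives $s\ge e^{-10\epsilon'N}$. Hence, for $s\le t\le S$,
\[
|U(t,x)|\le Me^{20\epsilon'N+\Psi(x)/4}\qquad\text{and}\qquad
|u(t,x)|\le2Me^{\Psi(x)+20\epsilon'N}\le e^{\Psi(x)+\epsilon N}.
\]
On $[s,s+h]\times[y-h,y+h]$ we have $|U|\le e^{N/2}$ and, by Step 1 again,
\[
|v-v(s,y)|\le e^{(1+\epsilon')N}(2h)^{1/5}\le2e^{(1-19\epsilon')N}.
\]
So $|u|\ge e^{(1-\epsilon)N}$ there.

Now take finitely many deterministic points $(s_i,y_i)$ in this range, with $s_1\le s_2\le\cdots$.
The events $\mathcal A_i=\{i\text{ is the first bad index}\}$ are disjoint, and $\mathcal A_i\in\calF_{s_i}$.
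Under $\PP(\cdot\,|\,\mathcal A_i)$ the noise after time $s_i$ is still white. Proposition \ref{P:Local} gives
\[
\PP(\Omega'\cap\mathcal A_i)\le C(R^2/A)^{1/4}\,\PP(\mathcal A_i).
\]
Sum over $i$, and let the finite set increase to a dense one. On $\Omega_M$, the event
$\calE((1-\epsilon')A,S-2T_1)$ can fail only if there is a bad point. By continuity of $v$, this proves
\eqref{E:Step}.

\Step{3} Let $A_j=KR^2(1-\epsilon')^{-j}$. Choose $K\ge K_0$ so large that the time losses $2C_1R^2/A_j$ sum
to at most $1$, and the right sides of \eqref{E:Step} for $A=A_j$ sum to at most $\zeta/2$.
This choice does not depend on $R$. Applying \eqref{E:Step} successively with $A=A_j,A_{j-1},\dots,A_1$, we get
\[
\PP\Big(\big(\Omega_M\cap\calE(A_j,T)\big)\setminus\calE(A_0,T-1)\Big)\le\zeta/2 .
\]
Since $v$ is bounded on $[0,T]\times[-R,R]$, the events $\Omega_M\cap\calE(A_j,T)$ increase to $\Omega_M$.
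Thus $\PP(\calE(A_0,T-1))\ge1-\zeta$. On this event $|v|\le M\exp(2^mKR^2)$ for $|x|\le R/2$.
Replace $R$ by $2R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Uni}]
What remains is a version of Tychonoff's uniqueness argument. Take $T$, $\zeta$ and $K'$ as in
Proposition \ref{P:Growth}. For $R\in\mathbb N$, let $\sigma_R$ be the first time at which
$|v|>e^{K'R^2}$ somewhere in $[-R,R]$. The event
\[
\Omega_*=\{\sigma_R\ge T-1\text{ for infinitely many }R\}
\]
has probability at least $1-\zeta$. Let $\delta_0=\min\{\delta_*,1/(192(K'+1))\}$. Fix $s\ge0$, and apply
Lemma \ref{L:Loc}(1) to $1_{\{v(s,\cdot)\equiv0\}}v(s+\cdot,\cdot)$ with $I=(-R,R)$ and $r=R/2$.
For $s<t\le s+\delta_0$ and $|x|\le R/2$ it gives
\[
\Norm{1_{\{v(s,\cdot)\equiv0,\ t\le\sigma_R\}}\,v(t,x)}_2\le Ce^{-R^2}.
\]
This is summable in $R$. Hence, if also $t\le T-1$, then $v(t,x)=0$ a.s.\ on
$\Omega_*\cap\{v(s,\cdot)\equiv0\}$. By continuity and induction over $s=0,\delta_0,2\delta_0,\dots$, the field $v$
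vanishes on $[0,T-1]\times\R$ a.s.\ on $\Omega_*$. Since $\zeta$ and $T$ are arbitrary, $u=U$.
\end{proof}

\section{Proof of Theorem \ref{T:Non}}\label{S:Non}
We replace $G$ in \eqref{E:Mild} by another fundamental solution, which carries very little from
a distant source toward the origin. Modifying the heat kernel by a Tychonoff solution is a classical
idea; see Jones \cite{Jones}. The functions $1-Z_y$ and $Z_y$ below play the roles of the sensitivity
function and its complement in feedback control \cite{Bode}.

\subsection{A modified heat kernel}
On the sector $\Sigma=\{|\arg\kappa|\le\pi/4\}$, let $\Theta(\kappa)=\kappa\log\kappa-\sqrt\kappa$.
By \eqref{E:Ray},
\[
\psi(r):=\re\Theta(r(1\pm i))=r\log(\gamma_cr)-c_0\sqrt r,\qquad c_0=2^{1/4}\cos(\pi/8).
\]
Define
\[
\calI(x)=\int_0^\infty e^{xr-\psi(r)}\,\ud r,\qquad
\calJ(y)=\int_0^\infty e^{yr-\Theta(r)}\,\ud r,\qquad\omega(x)=\calI(|x|).
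\]
For $y\ge0$ and $r_0=e^{y-1}$, Laplace's method gives
\begin{equation}\label{E:Lap}
\log\calI(y)=\frac{r_0}{\gamma_c}+c_0\sqrt{\frac{r_0}{\gamma_c}}+O(1+y),\qquad
\log\calJ(y)=r_0+\sqrt{r_0}+O(1+y).
\end{equation}
The leading terms of $\gamma_c\log\calI$ and $\log\calJ$ cancel. Since
$c_0\sqrt{\gamma_c}=\sqrt2\,e^{-\pi/8}\cos(\pi/8)<0.89$, the next terms give
\begin{equation}\label{E:Gain}
\calI(y)^{\gamma_c}/\calJ(y)\le C\exp(-c\,e^{y/2}),\qquad y\ge0.
\end{equation}

\begin{lemma}\label{L:Kernel}
There are smooth solutions $V_y(t,x)$ of the heat equation on $\R^2$, indexed by $y\in\R$ and vanishing
for $t\le0$, such that $\widetilde G(t,x,y)=G(t,x-y)-V_y(t,x)$ satisfies
\begin{equation}\label{E:Ker}
|\widetilde G(t,x,y)|\,\omega(y)^{\gamma_c}\le C\omega(x)\big(G(t,x-y)+e^{-|y|}\big)
\end{equation}
for all $t>0$ and $x,y\in\R$. Their derivatives are locally bounded in $(t,x,y)$.
Moreover $|V_0(t,x)|\le C\omega(x)$, and $V_0(\cdot,0)$ vanishes on no interval $(0,t_0)$.
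\end{lemma}
\begin{proof}
For $y<0$ we set $V_y(t,x)=V_{-y}(t,-x)$, so let $y\ge0$. For $\kappa\in\Sigma$, integrating along rays, put
\[
Z_y(\kappa)=\frac1{\calJ(y)}\int_\kappa^\infty e^{yz-\Theta(z)}\,\ud z
=1-\frac1{\calJ(y)}\int_0^\kappa e^{yz-\Theta(z)}\,\ud z .
\]
The two expressions agree by Cauchy's theorem. The function $Z_y$ is analytic inside $\Sigma$ and continuous
on $\Sigma$, and it decays there faster than any exponential. With $\partial\Sigma$ oriented upward, define
\[
V_y(t,x)=\frac1{2\pi i}\int_{\partial\Sigma}Z_y(\kappa)\,e^{\kappa^2t+\kappa(x-y)}\,\ud\kappa .
\]
Since $|e^{\kappa^2t}|=1$ on $\partial\Sigma$, this is a smooth real solution of the heat equation, with locally
bounded derivatives. For $t\le0$ we can close the contour inside $\Sigma$, so $V_y=0$.
The first expression for $Z_y$ gives
\[
\calJ(y)|V_y(t,x)|\le\int_0^\infty e^{yr-\psi(r)}\int_0^re^{s(x-y)}\,\ud s\,\ud r .
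\]
Consequently,
\begin{equation}\label{E:V}
|V_y(t,x)|\le\frac{\calI'(x\vee y)}{\calJ(y)}\quad\text{for all }x,\qquad
|V_y(t,x)|\le\frac{\calI(x)}{(x-y)\calJ(y)}\quad\text{for }x>y.
\end{equation}
For $x<y$ and $t>0$, a rotation of the contour in the Fourier integral for $G$ shows that
\[
G(t,x-y)=\frac1{2\pi i}\int_{\partial\Sigma}e^{\kappa^2t+\kappa(x-y)}\,\ud\kappa .
\]
So $\widetilde G$ is given by the same integral as $V_y$, with $1-Z_y$ in place of $Z_y$.
The second expression for $Z_y$ gives
\begin{equation}\label{E:Left}
\calJ(y)|\widetilde G(t,x,y)|\le\int_0^\infty e^{yr-\psi(r)}\int_r^\infty e^{-s(y-x)}\,\ud s\,\ud r
=\frac{\calI(x)}{y-x},\qquad x<y.
\end{equation}

The function $\log\calI$ is increasing and convex. By \eqref{E:Lap}, its derivative is at most $Ce^y$ on
$(-\infty,y+1]$. Thus $\calI'(x\vee y)\le Ce^y\calI(x)$ when $|x-y|\le e^{-y}$, and $\calI(y)\le C\calI(x)$ when
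$x\ge y-e^{-y}$. Use \eqref{E:Left} for $x<y-e^{-y}$ and \eqref{E:V} for the other $x$. We obtain
\[
|\widetilde G(t,x,y)|\le G(t,x-y)1_{\{x\ge y-e^{-y}\}}+Ce^y\,\frac{\calI(x)}{\calJ(y)} .
\]
Now \eqref{E:Ker} follows from \eqref{E:Gain}, since $\calI(x)\le\omega(x)$ and $\omega^{\gamma_c}\le C\omega$.

The bound on $V_0$ follows from \eqref{E:V}. By residues, for $r>0$,
\[
\int_0^\infty e^{-r^2t}V_0(t,0)\,\ud t=\frac{Z_0(r)}{2r}.
\]
For large $r$ this is at least $e^{-Cr\log r}$. If the bounded function $V_0(\cdot,0)$ vanished on $(0,t_0)$,
it would be $O(e^{-t_0r^2})$.
\end{proof}

\subsection{Construction of the solutions}
\begin{proof}[Proof of Theorem \ref{T:Non}]
Let $V=V_0$. The proof has two steps.

\Step{1} For $n\ge1$ define
\[
u_n(t,x)=J_0(t,x)+aV(t,x)+\int_0^t\int_\R\widetilde G(t-s,x,y)\rho_n(s,y)\,W(\ud s,\ud y),
\]
where $\rho_n(s,y)=1_{\{s>2/n,\ |y|\le n\}}\,\rho(u_n(s-1/n,y))$. This determines $u_n$ successively on time
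intervals of length $1/n$. The functions $V_y$ are smooth and caloric, and vanish for $t\le0$.
So the stochastic Fubini theorem shows that $u_n$ is continuous for $t>0$ and solves
$\partial_tu_n=\partial_x^2u_n+\rho_n\dot W$ weakly, with initial data $\mu$.

Fix $p\ge2$ and $T>0$, and let
\[
Y_n=\sup_{0<t\le T,\ x\in\R}t^{1/2}\Norm{u_n(t,x)}_p/\omega(x).
\]
By \eqref{E:Lap}, $ce^{x^2}\le\omega(x)\le\exp(Ce^{|x|})$, so $|J_0|+|aV|\le Ct^{-1/2}\omega$.
The hypothesis on $\rho$ gives
\begin{equation}\label{E:rhon}
\Norm{\rho_n(s,y)}_p\le C(1+Y_n)^{\gamma_c}s^{-\gamma_c/2}\omega(y)^{\gamma_c}.
\end{equation}
By Burkholder's inequality and \eqref{E:Ker},
\begin{align}
\Norm{(u_n-J_0-aV)(t,x)}_p^2
&\le C(1+Y_n)^{2\gamma_c}\omega(x)^2\int_0^t\big((t-s)^{-1/2}+1\big)s^{-\gamma_c}\,\ud s\notag\\
&\le C(1+Y_n)^{2\gamma_c}\omega(x)^2\,t^{1/2-\gamma_c}.\label{E:un}
\end{align}
The same estimate, applied successively on the intervals of length $1/n$, shows that $Y_n<\infty$.
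Hence $Y_n\le C+C(1+Y_n)^{\gamma_c}$. Since $\gamma_c<1$, we conclude that $\sup_nY_n<\infty$.

\Step{2} Apply \eqref{E:Duh} to $u_n-J_0$, with $g=\rho_n$. By \eqref{E:rhon} and \eqref{E:un}, on each compact
subset of $(0,\infty)\times\R$,
\[
\Norm{u_n(t,x)-u_n(t',x')}_p\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big),
\]
uniformly in $n$. Identify $W$ with its Brownian sheet. Then the pairs $(u_n,W)$ are tight for locally
uniform convergence, on $t>0$ for the first component. Let $(u,W)$ be a limit in law along a subsequence.

The increments of $W$ after time $t$ are independent of $(u_n,W)$ up to time $t$, and this property passes
to the limit. So $W$ is a white noise for the augmented filtration generated by $(u,W)$.
Jointly with $(u_n,W)$, the fields $\rho_n$ converge in law to $\rho(u)$, locally uniformly on $t>0$.
Approximating the stochastic integrals by Riemann sums, we pass to the limit in the weak equation on every
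interval $[t_0,t]$ with $t_0>0$. By \eqref{E:rhon} and \eqref{E:un}, the contribution of $(0,t_0)$ tends to zero
in $L^2(\Omega)$ as $t_0\to0$, uniformly in $n$. Thus $u$ satisfies the identity in Definition \ref{D:Sol}.

The moment bounds pass to $u$ by Fatou's lemma. For each $R$ we have
$\int_{-R}^RJ_0(t,x)^2\,\ud x\le Ct^{-1/2}$, so \eqref{E:un} also shows that $u$ is square integrable on bounded
sets. Finally, $\E[u_n]=J_0+aV$, and uniform integrability gives $\E[u]=J_0+aV$.
This proves Theorem \ref{T:Non}.
\end{proof}

\end{document}
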